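# A hook formula for the cycle classes of Newton strata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cycle class of every Newton stratum, in particular of the supersingular locus, in the moduli space of principally polarized abelian varieties of any dimension in any characteristic $p$. The class is a single Schubert polynomial in the Chern classes of the Hodge bundle, multiplied by $\prod(p^h-1)$, where $h$ runs over the hook lengths of a diagram read off from the Newton polygon. We prove the corresponding formulas for quaternionic Siegel spaces of arbitrary rank and for unitary Shimura varieties at split primes.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$ and $W=W(k)$. Chow groups have rational coefficients.

Deuring's mass formula says that the supersingular locus of the modular curve has class $(p-1)\lambda_1$. Li and Oort [LO] found the dimension and the number of components of the supersingular locus $S_g\subset\mathcal A_g\otimes k$. Bültel [Bü] showed that on the quaternionic Siegel space of rank $4$ the supersingular components are Fermat surfaces. Such explicit descriptions give the cycle class only in small rank. The best previous results on cycle classes known to us are these.

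* Van der Geer [Ge] computed the classes of the $p$-rank strata. Ekedahl and van der Geer [EG] treated all Ekedahl–Oort strata, and Wedhorn and Ziegler [WZ] extended this to Hodge type. These results concern loci determined by the $p$-torsion. Newton strata in general are not such loci.
* Brokemper [Bro] computed the Chow rings of stacks of truncated displays.
* The class $[S_3]$ is due to Ekedahl and van der Geer; see [Ge, GH].
* Van der Geer and Harashita [GH] give a value for $[S_4]$ and state that $[S_g]$ is an undetermined multiple of $\lambda_g\lambda_{g-2}\cdots$. They leave open the multiple and the classes of the other Newton strata.

We solve both problems. Our answer also corrects the statements of [GH] for $g=4$ and $g=5$.

### Statement of results

A Newton polygon with slopes $\alpha_1\le\alpha_2\le\cdots$ is the function $\xi(m)=\alpha_1+\dots+\alpha_m$. In a family, $\mathcal N_\xi$ denotes the reduced closed locus where the polygon lies on or above $\xi$. We always take $\xi$ to be a polygon occurring in the family. We consider the following smooth $k$-varieties $S$.

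**(C)** $S$ is $\mathcal A_g\otimes k$, with a full level structure of level at least $3$ and prime to $p$. Here $p$ is arbitrary, $\mathcal H=H^1_{\rm cris}$, and $\omega$ is the Hodge bundle. Put $\epsilon=1$ and $J=\{1,\dots,g\}$.

**(D)** Let $p$ be odd and let $B$ be a definite quaternion algebra over $\mathbb Q$, split at $p$. Let $G$ be the identity component of the similitude group of a skew-Hermitian $B$-module of rank $g\ge3$ with a self-dual lattice at $p$. Then $S$ is the special fibre of the canonical model, at a neat level hyperspecial at $p$. Morita equivalence, as in [Bü], writes $H^1_{\rm cris}=\mathcal H^{\oplus2}$ and the Hodge bundle as $\omega^{\oplus 2}$. The crystal $\mathcal H$ has rank $2g$ and a perfect symmetric pairing. Newton polygons refer to $\mathcal H$. Put $\epsilon=-1$. There are two subcases:

* **(D+)** $G_{\mathbb Q_p}$ is split, and $J=\{1,\dots,g-2,g\}$;
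* **(D−)** $G_{\mathbb Q_p}$ is not split, and $J=\{1,\dots,g-1\}$.

Let $\overline S$ be a smooth projective toroidal compactification with normal crossings boundary, and put $\lambda_i=c_i(\omega)$. Define a partition $\mu=\mu(\xi)$ by
$$\mu_{i+1}=\#\{m\in J:\xi(m)>i\}\qquad(i\ge0).$$
It is strict because $\alpha_g\le 1/2$. Let $\ell$ be its number of nonzero parts, and set
$$H_\mu=\prod_{i=1}^{\ell}\prod_{a=1}^{\mu_i}(p^a-1)\prod_{i<j\le\ell}\frac{p^{\mu_i+\mu_j}-1}{p^{\mu_i-\mu_j}-1}.$$
This is $\prod(p^h-1)$ over the shifted hook lengths $h$ of $\mu$. Finally let $Q_\mu(\omega)=\operatorname{Pf}(Q_{\mu_i,\mu_j})_{i<j}$, with a zero part appended if $\ell$ is odd, where
$$Q_{a,b}=\lambda_a\lambda_b+2\sum_{i=1}^b(-1)^i\lambda_{a+i}\lambda_{b-i}.$$

**Theorem A.** *In $CH^*(\overline S)$, the closure of $\mathcal N_\xi$ has class*
$$[\overline{\mathcal N}_\xi]=\begin{cases}H_\mu\,Q_\mu(\omega)&\text{in case (C)},\\ 2^{-\ell}H_\mu\,Q_\mu(\omega)&\text{in case (D+)},\\ 2^{-\ell}H_\mu\prod_{i=1}^\ell(p^{\mu_i}+1)\,Q_\mu(\omega)&\text{in case (D−)}.\end{cases}$$

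For the supersingular locus studied in [Bü], this gives $\frac1{32}(p-1)^2(p^3-1)(p^4-1)\lambda_1^4$.

**Theorem B.** *Let $S$ be a smooth quasi-projective $k$-variety carrying a $p$-divisible group of dimension $d$ and codimension $c$, with Hodge bundle $\omega$ and surjective Kodaira–Spencer map. Put $\mu_{i+1}=\#\{0\le j<c:\xi(c+i-j)>i\}$ for $0\le i<d$. Then*
$$[\mathcal N_\xi]=\prod_h(p^h-1)\cdot s_\mu(\omega)\quad\text{in }CH^*(S),$$
*where $h$ runs over the ordinary hook lengths of $\mu$, and $s_\mu$ is the Schur function of the Chern roots.*

Theorem B applies to unitary Shimura varieties for an imaginary quadratic field in which $p$ splits. We do not treat inert primes.

Put $\mathsf m_n=\prod_{i=1}^n(p^i+(-1)^i)$ for odd $n$, and $\mathsf m_n=\prod_{i=1}^{n/2}(p^{4i-2}-1)$ for even $n$.

**Corollary C.** *For all $g$ and $p$,*
$$[S_g]=\mathsf m_1\mathsf m_2\cdots\mathsf m_g\;Q_{(g,g-2,g-4,\dots)}(\omega).$$
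*Let $Z$ be an irreducible component of $S_g$, of dimension $\delta=\lfloor g^2/4\rfloor$. For a strict partition $\kappa$ of $\delta$, the degree of $Q_\kappa(\omega)$ on $Z$ is $\mathsf m_1\cdots\mathsf m_{g-1}$ if $\kappa=(g-1,g-3,\dots)$, and is zero otherwise. In particular*
$$\deg(\lambda_1^\delta|_Z)=2^{\delta-\lfloor g/2\rfloor}\,\delta!\,\prod_h\frac{p^h-1}{h},$$
*with $h$ running over the shifted hook lengths of $(g-1,g-3,\dots)$.*

Theorem A recovers van der Geer's $p$-rank formula and the known classes $[S_g]$ for $g\le3$. For example,
$$\begin{aligned}[S_3]&=(p-1)^2(p^3-1)(p^4-1)\,\lambda_1\lambda_3,\\ [S_4]&=(p-1)^2(p^2-1)(p^3-1)(p^4-1)(p^6-1)\,\lambda_2\lambda_4,\\ [S_5]&=(p-1)^3(p^3-1)^2(p^4-1)(p^5-1)(p^6-1)(p^8-1)\,(\lambda_1\lambda_3\lambda_5-2\lambda_4\lambda_5).\end{aligned}$$
The second line is $p+1$ times the value in [GH, Theorem 1.2]; §9 gives a separate check of this factor. The third line is not a multiple of $\lambda_1\lambda_3\lambda_5$, since the square-free monomials in the $\lambda_i$ are linearly independent. Thus the monomial in [GH, Theorem 1.1] must be replaced by the Pfaffian.

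### Method

We present Dieudonné modules by Hermitian matrices over the Cartier ring, and extend the Newton polygon to all such matrices. These matrices form an affine space with a torus action, so each Newton locus has an equivariant class, which is a polynomial. We determine that polynomial by restricting it to special families, following the idea of Rimányi's method for Thom polynomials [Ri]. For $1\times1$ matrices, our description of the Newton polygon is a form of Oort's Cayley–Hamilton method [Oo1].

Sections 2–7 prove Theorem A.

## 2. Preliminaries

### Schur Q-functions

Let $\Gamma=\mathbb Q[\mathsf p_1,\mathsf p_3,\dots]$ be the ring generated by the odd power sums. Schur's functions $Q_\kappa$, for strict $\kappa$, form a basis. For a virtual bundle $E$, define $f\mapsto f\langle E\rangle$ on $\Gamma$ by $\mathsf p_n\mapsto\frac12 n!\operatorname{ch}_n(E)$. If $c(E)c(E^\vee)=1$, then $Q_\kappa\langle E\rangle$ is the Pfaffian $Q_\kappa(E)$ above.

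We use three known facts.

**(Q1)** [Mac, III.8] Adjoining one variable $w$ gives
$$Q_\kappa(\,\cdot\,,w)=\sum_\eta c_{\kappa\eta}\,w^{|\kappa|-|\eta|}Q_\eta,\qquad c_{\kappa\eta}>0,$$
where $\eta$ runs over the strict partitions with $\kappa_1\ge\eta_1\ge\kappa_2\ge\eta_2\ge\cdots$.

**(Q2)** [Pr, §6] Let $\mathcal R_m$ be the quotient of $\mathbb Q[x_1,\dots,x_m]$ by the positive-degree Weyl invariants of $\mathrm{Sp}_{2m}$ if $\epsilon=1$, or of $\mathrm{SO}_{2m}$ if $\epsilon=-1$. Put $b(m)=m$ or $b(m)=\max(m-1,0)$ respectively. The kernel of $\Gamma\to\mathcal R_m$, $\mathsf p_n\mapsto\frac12\sum x_i^n$, is spanned by the $Q_\kappa$ with $\kappa_1>b(m)$.

**(Q3)** Kawanaka's principal specialization ([Ro], [WW, Theorem B]), evaluated at $1/p$, reads
$$Q_\mu(p^{-1},p^{-2},\dots)=\frac{\Pi_\mu}{H_\mu},\qquad \Pi_\mu=\prod_{i\ge0}\ \prod_{i\le j<i+\mu_{i+1}}(p^i+p^j).$$

**Lemma 2.1.** *The kernel of*
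$$\Gamma\to\mathcal R_m[w_1,\dots,w_j],\qquad \mathsf p_n\mapsto\tfrac12\sum x_i^n+\sum w_i^n,$$
*is spanned by the $Q_\kappa$ with $\kappa_{j+1}>b(m)$.*

*Proof.* Apply (Q1) $j$ times. Every $Q_\eta$ that appears has $\eta_1\ge\kappa_{j+1}$, so the listed elements map to zero. For the other $\kappa$, the lexicographically leading term of the image is a positive multiple of $w_1^{\kappa_1}\cdots w_j^{\kappa_j}Q_{(\kappa_{j+1},\dots)}$. These images are independent by (Q2). ∎

### Newton strata

For a Dieudonné module $M$ put $a(M)=\dim M/(FM+VM)$.

**Lemma 2.2.** *The locus $\mathcal N_\xi$ has pure codimension $|\mu|=\sum_{m\in J}\lceil\xi(m)\rceil$. In case (C), $a\le1$ generically on each component. In case (D+), $a$ is even everywhere on $S$, and in case (D−) it is odd.*

*Proof.* Case (C) is Oort's theorem [Oo2].

In case (D), write the adjoint Hodge cocharacter as $(\frac12,\dots,\frac12)$ and the adjoint Newton point as $\zeta$, so that $|\zeta_i|=\frac12-\alpha_i$. Pair $(\frac12,\dots,\frac12)-\zeta$ with the Galois orbit sums of fundamental weights. By Chai [Ch] (see [Vi2, §3.2]), such a pairing is integral whenever the corresponding simple roots do not vanish on $\zeta$, and the ceilings of the pairings determine the order on Newton points. By Hamacher [Ha], the closed stratum has pure codimension equal to the sum of these ceilings.

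The pairings at the nodes $m\le g-2$ are $\xi(m)$. In case (D−) the remaining pairing is $\xi(g-1)$. In case (D+) the remaining two are
$$\tfrac12\bigl(\xi(g)+|\zeta_g|-\zeta_g\bigr),\qquad\tfrac12\bigl(\xi(g)-1+|\zeta_g|+\zeta_g\bigr).$$
The first is integral if $\zeta_g>0$, and the second if $\zeta_g<0$. So their ceilings are always $\lceil\xi(g)/2\rceil$ and $\lceil(\xi(g)-1)/2\rceil$, with sum $\lceil\xi(g)\rceil$. All the ceilings are monotone in $\xi$. Hence $\mathcal N_\xi$ is a single closed group-theoretic stratum, of the stated codimension.

By the results of Ogus and Moonen recalled in [Bü, §2.1], $a(M)$ is even exactly when $F$ preserves each of the two families of maximal isotropic subspaces of $M[1/p]$. Here $F=\mathsf b\sigma$ with $\mathsf b$ in the connected group $G$. So this happens exactly when $G_{\mathbb Q_p}$ is split. ∎

Call an integer $r\ge0$ *admissible* if it is even in case (D+) and odd in case (D−). In case (C) every $r$ is admissible.

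## 3. The Newton function of a module

Let $\mathbb D=W[F,V]$ be the Dieudonné ring. Fix an integer $N$ larger than the height under consideration. For a $k$-algebra $R$, let $\mathbb E(R)$ be the $p$-typical Cartier ring modulo $(F^N,V^N)$. Its elements are uniquely of the form
$$\sum_{0\le i,j<N}V^i[a_{ij}]F^j,\qquad a_{ij}\in R,$$
and $F[a]=[a^p]F$, $[a]V=V[a^p]$, $FV=VF=p$. The sums supported on $i=j$ form the subring $W_N(R)$. The map $\mathbb E(R)\to R$ has nilpotent kernel. There is an anti-involution $(V^i[a]F^j)^*=V^j[a]F^i$.

We have $\mathbb E(k)=\mathbb D/(F^N,V^N)$. Modules are left modules, and $\operatorname{coker}P$ means the quotient by the rows of a matrix $P$.

Let $u\in(0,1)$ be rational. Choose $q\geq 1$ with $qu\in\mathbb Z$, and adjoin a central element $\pi$ with $\pi^q=p$. Put
$$\mathcal O=\varprojlim_n\,(W[\pi]/p^n)((\tau)),\qquad \tau w=\sigma(w)\tau\quad (w\in W).$$
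This is a noncommutative discrete valuation ring with uniformizer $\pi$ and residue skew field $k((\tau))$. Normalize its valuation by $v(p)=1$. Map $\mathbb D\to\mathcal O$ by
$$F\mapsto p^u\tau,\qquad V\mapsto p^{1-u}\tau^{-1}.$$
For a finitely generated $\mathbb D$-module $M$ define the *Newton function*
$$\nu_M(u)=\tfrac1q\operatorname{length}_{\mathcal O}(\mathcal O\otimes_{\mathbb D}M)\in[0,\infty].$$
By the theory of elementary divisors it is independent of $q$. It is additive in direct sums. For a square matrix $P$ over $\mathbb D$ we have $\nu_{\operatorname{coker}P}(u)=v(\det P)$, with Dieudonné's determinant.

**Lemma 3.1.**

1. *If $M=\mathbb D/\mathbb D\sum V^i[a_{ij}]F^j$, then $\nu_M(u)=\min\{(1-u)i+uj:a_{ij}\ne0\}$.*
2. *If $M$ is a Dieudonné module of rank $c+d$ with polygon $\xi$ and $\dim M/FM=d$, then*
$$\nu_M(u)=\nu_\xi(u):=\min_{0\le m\le c+d}\bigl(\xi(m)+(c-m)u\bigr)\le\min\bigl(cu,\,d(1-u)\bigr).$$
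3. *For $t\le N\min(u,1-u)$, the condition $\nu_M(u)\ge t$ is unchanged on replacing $M$ by $M/(F^N,V^N)M$.*
4. *The set of $P\in\operatorname{Mat}_r(\mathbb E(k))$ with $\nu_{\operatorname{coker}P}(u)\ge t$ is Zariski closed.*

*Proof.* (1) Distinct terms of equal valuation $i+u(j-i)$ carry different powers $\tau^{j-i}$, so they cannot cancel.

(2) Put $\mathbb M=\mathcal O\otimes_WM$. On $\mathbb M[1/p]$ consider the linear map $\Phi(x\otimes m)=x\tau^{-1}\otimes Fm$. Then $\mathcal O\otimes_{\mathbb D}M$ is the quotient of $\mathbb M$ by
$$(\Phi-p^u)\mathbb M+(p^{1-u}-p\Phi^{-1})\mathbb M=(\Phi-p^u)\bigl(\mathbb M+p^{1-u}\Phi^{-1}\mathbb M\bigr).$$
The lattice in the last bracket contains $\mathbb M$ with normalized colength $du$. Hence $\nu_M(u)=v(\det(\Phi-p^u))-du$.

For sufficiently divisible $q$, the Dieudonné–Manin theorem makes $\Phi$ diagonal with entries $p^{\alpha_i}\tau^{-1}$. So $\nu_M(u)=\sum_i\min(\alpha_i,u)-du$, which is the stated minimum.

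(3) The replacement reduces $\mathcal O\otimes_{\mathbb D} M$ modulo $p^{N\min(u,1-u)}$. The claim follows from elementary divisors.

(4) Put $A=W[\pi]/p^{N\min(u,1-u)}$, and let $C$ be the cokernel of $\tau^NP$ over $A[[\tau]]$. The length of $C[\tau^{-1}]$ over $A((\tau))$ is $q\nu$, where $\nu=\nu_{\operatorname{coker}P}(u)$. Dévissage to $k[[\tau]]$-modules gives
$$\operatorname{length}_W(C/\tau^nC)-\operatorname{length}_W(\ker\tau^n|_C)=nq\nu.$$
The second term is bounded in $n$. Therefore $\nu\ge t$ if and only if $\operatorname{length}_W(C/\tau^nC)\ge nqt$ for all $n$.

Each $C/\tau^nC$ is presented by a matrix of Witt vectors depending algebraically on $P$. A lower bound on its length is a divisibility condition on the maximal minors, and so is closed. ∎

Define
$$\Delta=\{(i,j)\in\mathbb Z_{\ge0}^2:(1-u)i+uj<\nu_\xi(u)\text{ for some }u\}.$$
This is a Young diagram. By convexity of $\xi$,
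$$\Delta=\{(i,j):0\le i<d,\ 0\le j<c,\ \xi(c+i-j)>i\}.\tag{1}$$
In Theorem A we have $c=d=g$ and $\nu_\xi(u)=\nu_\xi(1-u)$, so $\Delta$ is symmetric.

## 4. A universal class

Let $\mathrm{Herm}_r$ be the scheme of matrices $P\in\operatorname{Mat}_r(\mathbb E)$ with $P^*=\epsilon P$, where $*$ includes transposition. It is an affine space. The torus $T_r=\mathbb G_m^r$ acts linearly by $P\mapsto[z]P[z]$. The coefficient of $V^i[\,\cdot\,]F^j$ in the entry $P_{ab}$ has weight $p^iy_a+p^jy_b$.

Let $Z_r\subset \mathrm{Herm}_r$ be the closed set where $\nu_{\operatorname{coker}P}\ge\nu_\xi$. Let $\Sigma_r$ be the reduced union of its components of codimension exactly $|\mu|$. Then
$$\theta_r=[\Sigma_r]\in CH^*_{T_r}(\mathrm{Herm}_r)=\mathbb Q[y_1,\dots,y_r]$$
is symmetric and homogeneous of degree $|\mu|$.

To compare different $r$, we glue these spaces into a Grassmannian. Give $\mathbb E^{2r}$ a basis $e_i,f_i$ and the form with $\langle ax,by\rangle=a\langle x,y\rangle b^*$ whose only nonzero values on the basis are
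$$\langle e_i,f_i\rangle=1,\qquad\langle f_i,e_i\rangle=-\epsilon.$$
Let $X_r$ parametrize the totally isotropic submodules $\Lambda$ that are Zariski locally spanned by $r$ members of a basis. The torus acts by $e_i\mapsto[z_i]e_i$ and $f_i\mapsto[z_i^{-1}]f_i$. Put
$$\Lambda_0=\operatorname{span}(f_1,\dots,f_r),\qquad\mathcal M(\Lambda)=\mathbb E^{2r}/(\Lambda+\Lambda_0).$$

Reduction modulo $(F,V)$, denoted by a bar, maps $X_r$ to the usual maximal isotropic Grassmannian $\overline X_r$. Define the equivariant virtual bundle
$$\mathcal K=k^{2r}/\overline\Lambda_0-\overline\Lambda.$$

For $I\subset\{1,\dots,r\}$, put $(e_i',f_i')=(e_i,f_i)$ if $i\in I$, and $(e_i',f_i')=(f_i,-\epsilon e_i)$ otherwise. The modules
$$\Lambda=\operatorname{span}\Bigl(f_i'+\sum_jP_{ij}e_j'\Bigr)_{i},\qquad P\in\mathrm{Herm}_r,$$
form a chart $U_I$ with origin $o_I$. A matrix over $\mathbb E$ is invertible when its reduction is. So $U_I$ is the full preimage of a standard chart of $\overline X_r$. Thus $X_r$ is a smooth scheme, locally a product of $\overline X_r$ with an affine space.

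Eliminating the generators $f_i'$ with $i\notin I$ gives
$$\mathcal M(\Lambda)=\operatorname{coker}P_I\quad\text{on }U_I,\tag{2}$$
where $P_I$ is the principal submatrix indexed by $I$.

By the Schubert cell decomposition, every point lies in a chart with $|I|=\dim(\overline\Lambda\cap\overline\Lambda_0)=a(\mathcal M)$. Let $X_r^\circ$ be the union of the $U_I$ with $|I|$ admissible. It is all of $X_r$ in case (C), and one connected component in case (D).

In $X_r^\circ$ take the closed set $\{\nu_{\mathcal M}\ge\nu_\xi\}$, and let $\Sigma$ be the reduced union of its components of codimension $|\mu|$. By (2), $\Sigma\cap U_I$ is the preimage of $\Sigma_{|I|}$ under a linear projection.

**Proposition 4.1.** *There is $\theta\in\Gamma$ of degree $|\mu|$ such that $\theta_r=\theta(y_1,\dots,y_r)$ for admissible $r$, and $[\Sigma]=\theta\langle\mathcal K\rangle$ in $CH^*_{T_r}(X_r^\circ)$ for every $r$.*

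*Proof.* Every equivariant class on $X_r$ is pulled back from $\overline X_r$ [Fu, Proposition 1.9]. A class on $\overline X_r$ is determined by its restrictions to the fixed points [Bri]. So a class on $X_r^\circ$ is determined by its restrictions to the $o_I$. The restriction of $[\Sigma]$ to $o_I$ is $\theta_{|I|}(y_i:i\in I)$.

Let $r$ be admissible. The points $\bar o_{\{1,\dots,r\}}$ and $\bar o_{\{1,\dots,r-2\}}$ lie on a rational curve fixed pointwise by the subtorus $y_{r-1}+y_r=0$. Hence
$$\theta_r(y_1,\dots,y_{r-2},t,-t)=\theta_{r-2}(y_1,\dots,y_{r-2}).$$
In case (C), the curve of weight $2y_r$ likewise gives $\theta_r(y_1,\dots,y_{r-1},0)=\theta_{r-1}$.

For $r\ge3|\mu|$, write $\theta_r$ uniquely as a polynomial in $\mathsf p_1,\mathsf p_2,\dots,\mathsf p_{|\mu|}$. Substitute $|\mu|$ pairs $(t_i,-t_i)$ for the last variables. The result does not depend on the $t_i$, so no even power sum occurs. The relations above show that the resulting $\theta\in\Gamma$ works for every admissible $r$.

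Finally, $\mathcal K|_{o_I}$ is the sum over $i\in I$ of a line of weight $y_i$ minus a line of weight $-y_i$. So $\theta\langle\mathcal K\rangle$ and $[\Sigma]$ have the same restrictions to all $o_I$. ∎

Let $\phi\in\Gamma$ be obtained from $\theta$ by substituting $(p^n-1)\mathsf p_n$ for $\mathsf p_n$. Then
$$\theta\langle E^{(p)}-E\rangle=\phi\langle E\rangle,\qquad\phi(p^{-1},p^{-2},\dots)=\theta(1,0,0,\dots).\tag{3}$$

## 5. The class is a multiple of $Q_\mu$

Let $\mathcal D_m(R)$ be $\mathrm{Sp}_{2m}(W_N(R))$ if $\epsilon=1$, and $\mathrm O_{2m}(W_N(R))$ if $\epsilon=-1$. View a point as an isometry $\Psi:M'\to M$. Here $M$ and $M'$ have hyperbolic bases $t_i,l_i$ and $t_i',l_i'$, with $\langle t_i,l_i\rangle=\langle t_i',l_i'\rangle=1$.

Negate the form on $M'$. Then $\mathbb E\otimes_{W_N}(M\oplus M')$ has the basis
$$e_i=t_i,\qquad f_i=l_i-Vl_i',\qquad e_{m+i}=l_i',\qquad f_{m+i}=\epsilon(t_i'-Ft_i).$$
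This is a basis of the kind used in §4. The only pairing that needs a check is $\langle l_i-Vl_i',\,t_i'-Ft_i\rangle=\epsilon F^*-\epsilon V=0$.

The module $\Lambda$ spanned by the $x'-\Psi x'$, for $x'\in M'$, is isotropic. We obtain a morphism $\gamma:\mathcal D_m\to X_{2m}$, and
$$\mathcal M(\gamma(\Psi))=(\mathbb E\otimes M)\big/\bigl(F\otimes t_i-1\otimes\Psi t_i',\ \ 1\otimes l_i-V\otimes\Psi l_i'\bigr).\tag{4}$$
This is the truncation of Zink's Cartier module of the display with matrix $\Psi$ [Zi]. At a $k$-point it is the truncation of the Dieudonné module defined by any lift of $\Psi$ to $W$.

Let $z\in T_m$ multiply $l_i,t_i,l_i',t_i'$ by $[z_i],[z_i^{-1}],[z_i^p],[z_i^{-p}]$ respectively. The commutation rules show that this action is diagonal in the basis $e,f$. So $\gamma$ is equivariant for a homomorphism $T_m\to T_{2m}$.

Let $L$ be the equivariant bundle spanned by the $\bar l_i$. Then
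$$\gamma^*\mathcal K=(L^\vee+L^{(p)})-(L^\vee+L)=L^{(p)}-L.$$
On the component $\mathcal D_m^\circ=\gamma^{-1}(X^\circ_{2m})$, Proposition 4.1 and (3) give
$$\gamma^*[\Sigma]=\phi\langle L\rangle.\tag{5}$$
This component is nonempty, except for $m=0$ in case (D−).

**Lemma 5.1** (compare [Bro, WZ]). *We have $CH^*_{T_m}(\mathcal D_m^\circ)=\mathcal R_m$, with $x_i$ the Chern roots of $L$.*

*Proof.* Reduction from $W_N$ to $W_1$ is an iterated torsor under equivariant vector bundles. So we may replace $\mathcal D_m^\circ$ by a component of $\mathrm{Sp}_{2m}$ or $\mathrm O_{2m}$.

For left and right multiplication by $T_m\times T_m$, its Chow ring is that of the flag variety with its torus action. This is $\mathbb Q[x,x']/(f(x')\mp f(x))$, with $f$ running over the basic invariants. The sign is $+$ only for the Pfaffian on the non-identity component.

Restricting to our subtorus imposes $x'=px$. The relations become $(p^{\deg f}\mp1)f(x)=0$. ∎

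In particular $c(L)c(L^\vee)=1$.

**Proposition 5.2.** *The element $\phi$ is a multiple of $Q_\mu$.*

*Proof.* Fix $j$ with $\mu_{j+1}>0$, and choose $m$ as follows:

* in case (C), $m=\mu_{j+1}-1$;
* in case (D+) with $\mu_{j+1}=1$, $m=0$;
* otherwise, $m=\mu_{j+1}$.

In each case $b(m)=\mu_{j+1}-1$, and (1) gives $(j,j+m)\in\Delta$.

Consider the point of $X_2$ given by
$$P_0=\begin{pmatrix}0&F\\ \epsilon V&0\end{pmatrix}\in\mathrm{Herm}_2.$$
It is fixed by the subtorus $(y_1,y_2)=(pw,-w)$. For odd $n$ we have $\mathsf p_n(pw,-w)=(p^n-1)w^n$. The Newton function of $\operatorname{coker}P_0$ is at most $u+(1-u)=1$.

Take the orthogonal sum of $\gamma$ with $j$ copies of $P_0$. This is a $T_m\times T_j$-equivariant map $\mathcal D_m^\circ\to X^\circ_{2m+2j}$. On its image, Lemma 3.1(2) gives
$$\nu_{\mathcal M}(u)\le mu+j=(1-u)j+u(j+m).$$
Since $(j,j+m)\in\Delta$, this is less than $\nu_\xi(u)$ for some $u$. So the image misses $\Sigma$, and the pullback of $[\Sigma]$ is zero.

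By Proposition 4.1 and Lemma 5.1, this pullback is the image of $\phi$ under the map of Lemma 2.1. Hence every $Q_\kappa$ occurring in $\phi$ has $\kappa_{j+1}\ge\mu_{j+1}$. This holds for all $j$, and $|\kappa|=|\mu|$. So $\kappa=\mu$. ∎

## 6. Transversality and the constant

Let $\mathfrak e=\ker(\mathbb E(k[\varepsilon])\to\mathbb E(k))$, where $\varepsilon^2=0$. It is a square-zero ideal with basis $V^i[\varepsilon]F^j$, and $F\mathfrak e=\mathfrak eV=0$.

Put $\mathsf A=\mathbb E(k)/V\mathbb E(k)$. The rule $a\otimes a'\mapsto a^*[\varepsilon]a'$ on row vectors identifies
$$\mathsf A^r\otimes_k\mathsf A^r\cong\operatorname{Mat}_r(\mathfrak e).$$
Under this identification $*$ exchanges the two factors. Each tangent space of $\mathrm{Herm}_r$ is therefore $(\mathsf A^r\otimes\mathsf A^r)^\epsilon$, the $\epsilon$-eigenspace of the exchange.

Let $P$ be a $k$-point of $\mathrm{Herm}_r$. Put $\mathcal M=\operatorname{coker}P$ and $\mathfrak t=\mathcal M/V\mathcal M=\mathsf A^r/\mathsf A^rP$. Then
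$$\operatorname{Mat}_r(\mathfrak e)\big/\bigl(\operatorname{Mat}_r(\mathfrak e)P+P\operatorname{Mat}_r(\mathfrak e)\bigr)=\mathfrak t\otimes\mathfrak t.\tag{6}$$
Call a morphism $P:U\to\mathrm{Herm}_r$ from a smooth variety *versal at $x$* if the induced map $\rho:\operatorname{Tan}_xU\to(\mathfrak t\otimes\mathfrak t)^\epsilon$ is surjective.

**Lemma 6.1.** *Suppose $P$ is versal at $x$, and either $p$ is odd or $r\le1$. Then near $x$ the scheme $P^{-1}(\Sigma_r)$ is reduced, and is the union of the components of $P^{-1}(Z_r)$ of codimension $|\mu|$.*

*Proof.* Let $p$ be odd. The smooth connected group $\mathrm{GL}_r(\mathbb E)$ acts by $P\mapsto\mathsf g^*P\mathsf g$, preserving $Z_r$ and $\Sigma_r$. The image of the differential of the orbit map is the $\epsilon$-symmetrization of $\mathsf A^r\otimes\mathsf A^rP(x)$. This is the kernel of $(\mathsf A^r\otimes\mathsf A^r)^\epsilon\to(\mathfrak t\otimes\mathfrak t)^\epsilon$.

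So $\mathrm{GL}_r(\mathbb E)\times U\to\mathrm{Herm}_r$ is smooth at $(1,x)$. Smooth pullback preserves reducedness and codimension, which proves the claim.

If $p=2$ we are in case (C). The case $r=0$ is trivial. For $r=1$, Lemma 3.1 shows that $Z_1$ is the Hermitian part of the two-sided ideal
$$\{a_{ij}=0\text{ for all }(i,j)\in\Delta\}.$$
It is a coordinate subspace of codimension $|\mu|$. If $P(x)\in Z_1$, then the Hermitian part of $\mathfrak eP(x)+P(x)\mathfrak e$ is tangent to $Z_1$. So $P$ is transversal to $Z_1$ at $x$. ∎

**Proposition 6.2.** *The coefficient of $Q_\mu$ in $\phi$ is the constant in Theorem A.*

*Proof.* By (3) and (Q3), the coefficient is $H_\mu\,\theta(1)/\Pi_\mu$. We compute $\theta(1)$, using that the class of a coordinate subspace is the product of the weights of its equations.

*Case (C).* By Lemma 3.1 and (1), $Z_1$ is defined by $a_{ij}=0$ for $i\le j<i+\mu_{i+1}$. The weight of $a_{ij}$ is $(p^i+p^j)y_1$. So $\theta(1)=\Pi_\mu$.

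*Case (D−).* An element of $\mathrm{Herm}_1$ is
$$P_1=\sum_{i<j}\bigl(V^i[a_{ij}]F^j-V^j[a_{ij}]F^i\bigr).$$
Now $Z_1$ is defined by $a_{ij}=0$ for $i<j\le i+\mu_{i+1}$. So $\theta(1)=\Pi_\mu\prod_{i=1}^\ell\frac{p^{\mu_i}+1}2$.

*Case (D+).* With $P_1$ as above, let $U\subset\mathrm{Herm}_2$ be the affine space of matrices
$$P=\begin{pmatrix}P_1&\beta\\-\beta^*&F-V\end{pmatrix},\qquad\beta=\sum_iV^i[\beta_i].$$
It is stable under the subtorus $y_2=0$, and $\beta_i$ has weight $p^iy_1$. At the origin, $\mathfrak t=\mathsf A\oplus k$ and $(\mathfrak t\otimes\mathfrak t)^{\epsilon}=\wedge^2\mathsf A\oplus\mathsf A$. The variations of $P_1$ and $\beta$ fill these two summands, so $U$ is versal there.

To find $Z_2\cap U$, lift $P$ to $\mathbb D$ by the same formulas. For $u\le\frac12$, Gaussian elimination gives
$$v(\det P)=u+v\bigl(P_1+\beta(F-V)^{-1}\beta^*\bigr)\ \ge\ \min\Bigl(\min_{a_{ij}\ne0}\bigl((1-u)i+u(j+1)\bigr),\ \min_{\beta_i\ne0}i\Bigr).$$
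The first inner minimum, when finite, is strictly increasing in $u$, and the second is constant. So equality holds for all but at most one $u$. For $u\ge\frac12$ the same holds with $1-u$ in place of $u$.

By continuity of the right side and of $\nu_\xi$, the set $Z_2\cap U$ is given by
$$\beta_i=0\ \text{ for }(i,i)\in\Delta,\qquad a_{ij}=0\ \text{ for }(i,j+1)\in\Delta.$$
By (1), these are the $\beta_i$ with $i<\ell$ and the $a_{ij}$ with $i<j<i+\mu_{i+1}$. This subspace has codimension $|\mu|$ and contains the origin. By Lemma 6.1, the scheme $\Sigma_2\cap U$ has this subspace as its support and is generically reduced. Hence $\theta(1,0)=2^{-\ell}\Pi_\mu$. ∎

## 7. Proof of Theorem A

It remains to show that $[\overline{\mathcal N}_\xi]=\phi\langle\omega\rangle$. We may refine the cone decomposition, since the formula descends by push-forward.

We use the following known structure at the boundary ([MP, Proposition 1.3.5, Theorem 4.1.5, §4.3.1]; see also [An, §§2.3, 3.1]).

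* The crystal $\mathcal H$, with its pairing and Hodge filtration, extends to a logarithmic Dieudonné crystal on the integral model of $\overline S$.
* Each boundary stratum is smooth over a Shimura variety of the same kind and smaller rank, which carries the abelian part of the degeneration.
* The weight filtration shows that the polygon at a boundary point is that of the abelian part, with slopes $0$ and $1$ added.

Adding slopes $0$ and $1$ does not change $\mu$. Lemma 2.2 applies to the smaller Shimura varieties; in type D of rank at most $2$ these are points or curves, and the codimension statement is immediate. Hence the locus of boundary points with polygon on or above $\xi$ has codimension greater than $|\mu|$ in $\overline S$.

### Step 1. A map to $[\mathcal D_g^\circ/T_g]$

Over $W$, take the flag bundle of $\omega$. By Jouanolou's device, choose a torsor under a vector bundle on it whose total space is affine. Let $\widetilde R$ be the $p$-adic completion of the coordinate ring, and put $R=\widetilde R/p$ and $Y=\operatorname{Spec}R$. Then $Y\to\overline S$ is smooth and $CH^*(\overline S)\to CH^*(Y)$ is injective.

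Over $\widetilde R$ we can split $\omega=\bigoplus\mathcal L_i$ into line bundles, and split $\mathcal H=\omega^\vee\oplus\omega$ into isotropic summands. Choose a logarithmic Frobenius lift $\varphi$. The Frobenius of $\mathcal H$ multiplies the pairing by $p$ and is divisible by $p$ on $\varphi^*\omega$. Both statements hold on the interior, hence everywhere. So
$$\Psi=F\oplus p^{-1}F:\ \varphi^*\omega^\vee\oplus\varphi^*\omega\to\mathcal H$$
is an isometry.

Base change along the Frobenius-equivariant map $\widetilde R\to W(R)$. As $Y$ is affine, each $\mathcal L_i$ becomes isomorphic to the Teichmüller lift of its reduction. Local generators of the $\mathcal L_i|_Y$ therefore give bases $l_i,t_i$, with Frobenius pullbacks $l_i',t_i'$. Changing the generators changes these bases by the $T_g$-action of §5.

We obtain a morphism $Y\to[\mathcal D_g/T_g]$ under which $L$ pulls back to $\omega$. By the parity statement of Lemma 2.2 it lands in $[\mathcal D_g^\circ/T_g]$. Let $f$ be its composite with $\gamma$. By (5) and Lemma 5.1,
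$$f^*[\Sigma]=\phi\langle\omega\rangle,\qquad c(\omega)c(\omega^\vee)=1.\tag{7}$$

By (4) and Lemma 3.1, the preimage of $\{\nu_{\mathcal M}\ge\nu_\xi\}$ is the locus where the polygon lies on or above $\xi$. It has codimension $|\mu|$. Its components of that codimension are those of the preimage of $\overline{\mathcal N}_\xi$.

### Step 2. Versality

Let $x\in Y(k)$ lie over $S$. Near $x$, trivialize the torsor and choose a chart $U_I$. This gives a morphism $P=P_I$ to $\mathrm{Herm}_{|I|}$. We claim that it is versal at $x$.

Let $M$ be the Dieudonné module at $x$. Then $\mathcal M=M/(F^N,V^N)M$ and $\mathfrak t=M/(VM+F^NM)$. A tangent vector $\mathsf v$ has a Kodaira–Spencer class $\chi_{\mathsf v}:VM/pM\to M/VM$. The resulting map
$$\operatorname{Tan}_xY\to(M/VM\otimes M/VM)^\epsilon\to(\mathfrak t\otimes\mathfrak t)^\epsilon\tag{8}$$
is surjective. By counting dimensions, it suffices to show that $\ker\rho$ is contained in the kernel of (8).

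We first describe the module $\mathcal M_{\mathsf v}$ over $\mathbb E(k[\varepsilon])$. The relations (4) imply $F\otimes m=1\otimes Fm$ for all $m$. They also imply $1\otimes m=V\otimes(p^{-1}F)m$ for all $m$ lifting an element of the Hodge filtration. So the module (4) depends only on the value of the crystal on the Witt ring, with its filtration and Frobenius. It does not depend on the splitting or on $\varphi$.

We may therefore compute over the completion $W[[z_1,z_2,\dots]]$ at $x$, using $\varphi(z_i)=z_i^p$. The vector $\mathsf v$ gives a map $z_i\mapsto[c_i\varepsilon]$ to $W(k[\varepsilon])$, which kills $(z)^2$. Modulo $(z)^2$, the connection identifies $\mathcal H$ with the constant module $M$. Since $d\varphi\equiv0\bmod(z)$, Frobenius takes constant values in this trivialization.

Thus the following relations hold in $\mathcal M_{\mathsf v}$, for $m\in M$ and for $l$ in a lift $M_1\subset M$ of the Hodge filtration:
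$$F\otimes m=1\otimes Fm,\qquad1\otimes l+[\varepsilon]\otimes\chi(l)=V\otimes V^{-1}l.\tag{9}$$
Here $\chi:M_1\to M$ lifts $\chi_{\mathsf v}$.

Suppose $\rho(\mathsf v)=0$. By (6), $P(\mathsf v)=(1+\eta)P(x)(1+\eta')$ for some matrices $\eta,\eta'$ over $\mathfrak e$. So there is an isomorphism, lifting the identity,
$$\mathcal M_{\mathsf v}\cong\mathbb E(k[\varepsilon])\otimes_{\mathbb E(k)}\mathcal M=\mathcal M\oplus\bigoplus_{i<N}V^i[\varepsilon]\otimes\mathfrak t.$$
Write the image of $1\otimes m$ as $m+\sum_iV^i[\varepsilon]\otimes\psi_i(m)$, with additive maps $\psi_i:M\to\mathfrak t$. Let $\bar\chi$ be $\chi_{\mathsf v}$ followed by the projection to $\mathfrak t$. Then (9) gives
$$\psi_i(FM)=0,\qquad\psi_0(l)=-\bar\chi(l),\qquad\psi_i(l)=\psi_{i-1}(V^{-1}l)\quad(i\ge1).$$
The last two identities hold for $l\in M_1$. By the first, they also hold for $l\in pM$. So they hold on $VM=M_1+pM$, and iterating gives
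$$\bar\chi(l)=-\psi_{N-1}(V^{N-1}l).\tag{10}$$

The dual space $\mathfrak t^\vee\subset VM/pM$ consists of the $l$ with $V^Nl\in pM$, that is, with $V^{N-1}l\in FM$. By (10), $\bar\chi$ vanishes on $\mathfrak t^\vee$. So $\mathsf v$ lies in the kernel of (8), which proves the claim.

### Step 3. Multiplicities

Take a general point of a component of the preimage of $\overline{\mathcal N}_\xi$ in $Y$. It lies over $S$. In case (C), Lemma 2.2 lets us choose a chart there with $|I|\le1$. In case (D), $p$ is odd. So Lemma 6.1 applies in either case.

It shows that this component is a generically reduced component of $f^{-1}(\Sigma)$. By Step 1, $f^{-1}(\Sigma)$ has no other components of codimension at most $|\mu|$. A generically reduced proper component has intersection multiplicity one [Fu, Proposition 7.1]. Hence $f^*[\Sigma]$ is the pullback of $[\overline{\mathcal N}_\xi]$.

Together with (7) and Propositions 5.2 and 6.2, this proves Theorem A. ∎

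## 8. Proof of Theorem B

We run the same argument without the pairing. By (1), $\Delta$ is the diagram of $\mu$. By Oort [Oo2], $\mathcal N_\xi$ has pure codimension $|\Delta|$, with $a\le1$ generically.

**The universal class.** Replace $\mathrm{Herm}_r$ by $\operatorname{Mat}_r(\mathbb E)$, and $X_r$ by the Grassmannian of all rank $r$ summands of $\mathbb E^{2r}$. Use the torus of rank $2r$ with weights $y_i$ on $e_i$ and $-z_i$ on $f_i$. The coefficient $a_{ij}$ of $P_{ab}$ then has weight $p^iz_a+p^jy_b$.

The charts are indexed by pairs $I,I'$ of equal size. On such a chart $\Lambda$ is complementary to the span of the $e_i$ with $i\in I$ and the $f_i$ with $i\notin I'$. The module $\mathcal M$ is the cokernel of the $I'\times I$ submatrix.

The class $\theta_r(y;z)$ is symmetric in each set of variables. The invariant curves show that it restricts to $\theta_{r-1}$ on $y_r+z_r=0$. As in Proposition 4.1, it is therefore a universal polynomial $\theta$ in the differences $\mathsf p_n(y)-\mathsf p_n(-z)$, for $n\ge1$. Moreover $[\Sigma]=\theta(\mathcal K)$, where now $\mathsf p_n\mapsto n!\operatorname{ch}_n$. Define $\phi$ as before.

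**Vanishing.** Let $(i,j)\in\Delta$. Consider the diagonal matrix with $i$ entries $V$ and $j$ entries $F$. Its Newton function is at most $(1-u)i+uj$, so it does not lie in $Z_{i+j}$.

The entry $V$ is fixed by $(y,z)=(px,-x)$, and the entry $F$ by $(y,z)=(w,-pw)$. So $\phi$ is killed by
$$\mathsf p_n\mapsto x_1^n+\dots+x_i^n-w_1^n-\dots-w_j^n.$$
By the hook theorem of Berele and Regev [BR], the kernel of this map is spanned by the $s_\kappa$ with $\kappa_{i+1}>j$. Hence $\phi$ is a multiple of $s_\mu$.

**The constant.** By Lemma 3.1(1), $\theta_1=\prod_{(i,j)\in\Delta}(p^iz+p^jy)$. Setting $y=1$ and $z=0$ gives $\phi(p^{-1},p^{-2},\dots)=\prod_\Delta p^j$. By [Mac, I.3, Example 2],
$$s_\mu(p^{-1},p^{-2},\dots)=\prod_\Delta p^j\Big/\prod_h(p^h-1).$$
So $\phi=\prod_h(p^h-1)\,s_\mu$.

**Pullback.** Form $Y$ over $k$ as in §7. Lift it to a smooth affine formal scheme, evaluate the crystal there, and lift the splittings. The modules $\Lambda_0=\operatorname{span}(t_i'-Ft_i,\ l_j-Vl_j')$ and $\Lambda=\operatorname{span}(x'-\Psi x')$ define $f$. As before, $f^*\mathcal K=\omega^{(p)}-\omega$.

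At a general point of $\mathcal N_\xi$ choose a chart of size at most $1$. The quotient $\mathfrak e/(\mathfrak eP+P\mathfrak e)$, which is the target of $\rho$, has dimension $\dim(\mathcal M/F\mathcal M)\cdot\dim\mathfrak t$.

The derivation of (10) did not use the pairing. So for $\mathsf v\in\ker\rho$, the map $\bar\chi$ vanishes on $\{l\in VM/pM:V^{N-1}l\in FM\}$. This space is the isomorphic image under $V$ of $\ker(V^N|_{M/FM})$, and has dimension $\dim\mathcal M/F\mathcal M$.

Surjectivity of the Kodaira–Spencer map now forces $\rho$ to be surjective. The ideal argument of Lemma 6.1 gives transversality to $Z_1$. So all multiplicities are one, and $[\mathcal N_\xi]=\phi(\omega)$. ∎

## 9. The supersingular locus

*Proof of Corollary C.* For $\xi(m)=m/2$ we have $\mu=(g,g-2,\dots)$. Directly from the definitions, for $g\geq 2$,
$$\frac{H_{(g,g-2,\dots)}}{H_{(g-2,g-4,\dots)}}=\prod_{\substack{1\le a\le g\\ a\text{ odd}}}(p^a-1)\prod_{\substack{g\le a\le2g-2\\ a\text{ even}}}(p^a-1)=\mathsf m_g\mathsf m_{g-1}.$$
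Since $H_{(1)}=\mathsf m_1$, this gives the formula for $[S_g]$.

By Rapoport–Zink uniformization, each component of $S_g$ is the image of a component of the Rapoport–Zink space. The map is birational because the level is at least $3$. The self-quasi-isogenies permute the latter components transitively [LO, Vi1]. So all components of $S_g$ have the same Chern numbers of $\omega$. By [LO] and the mass formula, their number is $\mathsf m_g\deg(\lambda_1\cdots\lambda_g)$; see [GH, §3].

By Schubert calculus on the Lagrangian Grassmannian [Pr], for $|\kappa|=\delta$ the product $Q_\mu(\omega)Q_\kappa(\omega)$ is $\lambda_1\cdots\lambda_g$ if $\kappa=(g-1,g-3,\dots)$, and is zero otherwise. This gives the degrees of the $Q_\kappa(\omega)$ on $Z$. The last formula follows from the identity [Mac, III.8]
$$Q_1^\delta=\sum_{|\kappa|=\delta}2^{\delta-\ell(\kappa)}\frac{\delta!}{\prod h}\,Q_\kappa,$$
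where $h$ runs over the shifted hook lengths of $\kappa$. ∎

**A check for $g=4$.** Since our value differs from that of [GH], we sketch a second computation, up to powers of $p$. It is not used in any proof.

A Li–Oort component parametrizes lattices $M$ of colength $6$ in a fixed superspecial lattice $M_0$. A general $M$ is generated by one vector. So the pairs $(M,v)$ with $v\in M/F^3M_0$ map generically bijectively onto the subvariety of $M_0/F^3M_0\cong\mathbb A^{12}$ where $\langle v,Fv\rangle$ and $\langle v,F^2v\rangle$ are integral.

Under Teichmüller scaling these two equations have weights $1+p$ and $1+p^2$. Pushing forward the equivariant class gives $\deg c_4(M_0/M)=(1+p)(1+p^2)$.

On the other hand, $(p^n-1)\operatorname{ch}_n(M_0/M)=\operatorname{ch}_n(\omega^{(p)})$ for $n\geq 1$. Since $\lambda_4=0$ on the component, this gives $c_4(M_0/M)=\lambda_1\lambda_3/\bigl((p-1)^3(p^3-1)\bigr)$, up to a power of $p$. Therefore
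$$\deg(\lambda_1\lambda_3|_Z)=(p-1)^2(p^3-1)(p^4-1)=\mathsf m_1\mathsf m_2\mathsf m_3.$$
This agrees with Corollary C, including the factor $p+1$.
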